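\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\uo}{\underline{\omega}}

\begin{document}

\title[Optimal invariance principles for expanding RDS]{Optimal rates in the almost sure invariance principle for random expanding dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

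\begin{abstract}
We prove the annealed vector-valued almost sure invariance principle for random expanding dynamical systems with the Koml\'os--Major--Tusn\'ady error $O(\log n)$, together with the corresponding exponential inequality. The hypothesis is the spectral gap under which Aimino, Nicol and Vaienti obtained the error $o(n^{1/4+\epsilon})$, and the new rate is optimal whenever the limiting covariance is not zero. For a single map, this proves a conjecture of Cuny, Dedecker, Korepanov and Merlev\`ede. We also obtain the error $O(\log n)$ in the quenched invariance principle for uniformly mixing random systems.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Strong approximation for dynamical systems: a brief survey}

A process satisfies an almost sure invariance principle (ASIP) if its partial sums can be coupled with a Gaussian random walk in such a way that the two paths stay close. For iid summands with an exponential moment, Koml\'os, Major and Tusn\'ady \cite{KMT} showed that the distance at time $n$ can be made $O(\log n)$. Their theorem was extended to random vectors by Einmahl \cite{Ein} and, with the exact rate in full generality, by Zaitsev \cite{Zai}.

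For dynamical systems, a vector-valued ASIP was proved by Melbourne and Nicol \cite{MN09}. Gou\"ezel \cite{G10} then showed that, for bounded observables, a spectral gap gives the error $o(n^{1/4+\epsilon})$ for all $\epsilon>0$. Aimino, Nicol and Vaienti \cite{ANV} studied iid compositions of maps whose annealed transfer operator has a spectral gap. Their strongest form of the annealed central limit theorem is a vector-valued ASIP with this error \cite[Section 3]{ANV}. A quenched ASIP for piecewise expanding maps is proved in \cite{DFGV1}. Dragi\v{c}evi\'c and Hafouta \cite{DH} obtained the quenched error $o(n^{1/4+\epsilon})$ for vector-valued observables; see also \cite{DHS} for cocycles expanding on average, and Dolgopyat and Hafouta \cite{DoH} for sequential systems.

Better rates are known when the process has additional structure. Berkes, Liu and Wu \cite{BLW} reached the error $o(n^{1/p})$ for functions of iid sequences with $p$ moments, and Karmakar and Wu \cite{KW} treated vectors. Korepanov \cite{Kor} deduced from \cite{BLW} the error $o(n^\epsilon)$ for Young towers with exponential tails. The best bound we know for these systems is $O((\log n)^2)$, for scalar H\"older observables. It is due to Cuny, Dedecker, Korepanov and Merlev\`ede, who conjectured \cite[Section 1]{CDKM} that the rate is $O(\log n)$ for the doubling map, and expected the same for all nonuniformly expanding maps with exponential return times. For random matrix products, the recent paper \cite{BM} gives the error $O((\log n)^3)$. The rate $O(\log n)$ itself was obtained by Merlev\`ede and Rio \cite{MR} for geometrically ergodic Markov chains, and by Bashtova and Shashkin \cite{BS} for vector-valued cumulative processes. These two results rely on exact regeneration times, which a spectral gap for a transfer operator does not provide.

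\subsection{Optimal rates: our new results}

We show that, under the assumptions of \cite{ANV}, the annealed ASIP holds with error $O(\log n)$ (Theorem \ref{main}). The observable may take values in $\R^d$, its covariance may be degenerate, and the initial measure need not be stationary. No aperiodicity condition and no Markov partition are needed. For each $n$ we also construct a coupling of the Birkhoff sums $S_k$ with a Gaussian random walk $W_k$ such that
$$\Prob\Big(\max_{k\le n}|S_k-W_k|>C\log n+x\Big)\le Ce^{-cx}\qquad\text{for all }x\ge0.$$
If the covariance is not zero, no coupling has error $o(\log n)$. Applied to a single map, the theorem proves the conjecture of \cite{CDKM}, for observables of any dimension (Corollary \ref{towers}).

These statements come from an abstract theorem which does not assume stationarity. It also yields a quenched ASIP with error $O(\log n)$ (Theorem \ref{quenched}). For this we assume uniform decay of correlations along all sequences of maps and a nondegenerate quenched covariance. Thus the quenched theorem, unlike the annealed one, does not cover systems which only expand on average.

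The proof has three parts. First, the sums over blocks of length $L$ are replaced by independent vectors with smooth densities, whose characteristic function is essentially the $L$-th power of the leading eigenvalue. Decoupling blocks through characteristic functions and smoothing is an idea from \cite{BP,G10}. What seems to be new is that we leave no gaps between the blocks and add noise only once. The noise is kept in a remainder of size $O(L)$, which is passed from each block to the next and whose law is restored at every step. The errors therefore do not accumulate. Second, the independent vectors are coupled with Gaussian ones by the dyadic scheme of \cite{KMT}. For smooth, almost Gaussian summands this scheme was studied by G\"otze and Zaitsev \cite{GZ}. We give a direct proof of what we need, replacing quantile transforms by the classical synchronous coupling of Langevin diffusions; a different substitute for them was found by Chatterjee \cite{Cha}. Third, Kantorovich duality and Gaussian isoperimetry turn the couplings obtained for different $L$ into one coupling with an exponential moment.

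\subsection{Plan of the paper}

Section \ref{framework} contains the assumptions and some examples. In section \ref{spectral} we state the annealed theorem and derive it from the abstract one. Sections \ref{smooth} to \ref{moments} prove the abstract theorem. Section \ref{sec_quenched} treats the quenched case.

Throughout, $c$ and $C$ are positive constants, not necessarily the same at each occurrence.

\section{Abstract framework and examples}\label{framework}

Let $(X,\mathcal A,m)$ and $(\Omega,\mathcal T,\mathbb P)$ be probability spaces. Let $T_\omega:X\to X$, $\omega\in\Omega$, be non-singular maps with $(\omega,x)\mapsto T_\omega x$ measurable. A sequence $\uo=(\omega_1,\omega_2,\ldots)$ is drawn according to $\tilde{\mathbb P}=\mathbb P^{\otimes\mathbb N}$, and we write $T^k_{\uo}=T_{\omega_k}\circ\cdots\circ T_{\omega_1}$. The transfer operator of $T_\omega$ with respect to $m$ is denoted by $P_\omega$. The annealed transfer operator $P$ is the positive contraction of $L^1(m)$ defined by
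$$\int_X Pf\cdot g\,dm=\int_\Omega\int_X f\cdot g\circ T_\omega\,dm\,d\mathbb P(\omega),\qquad g\in L^\infty(m).$$
We consider a complex Banach space $(\B,\|\cdot\|)$ and an observable $\varphi:X\to\R^d$ such that:
\begin{enumerate}
\item[(A1)] $\B$ is continuously embedded in $L^1(m)$ and contains the constants;
\item[(A2)] $P$ is bounded on $\B$, and there are a probability density $h\in\B$ and $\theta\in(0,1)$ with $\|P^nf-(\int f\,dm)h\|\le C\theta^n\|f\|$ for all $f\in\B$ and $n\ge 0$;
\item[(A3)] $\varphi$ is bounded, and multiplication by each component of $\varphi$ is a bounded operator on $\B$.
\end{enumerate}
These conditions follow from assumptions 1 to 6 of \cite[Section 2]{ANV} and the assumption made on observables in \cite[Section 3]{ANV}. The measure $\mu=h\,m$ is stationary. As in \cite{ANV}, $\mathcal M_\B$ is the set of probability measures with a density in $\B$.

\begin{example}[Random Lasota--Yorke maps]
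Take finitely many piecewise $C^2$ maps of $[0,1]$, chosen with probabilities $p_\omega>0$ such that $\sum_\omega p_\omega/\inf|T_\omega'|<1$. Suppose that every non-trivial interval is mapped onto $[0,1]$ by some composition of these maps. Then (A1)--(A3) hold with $\B={\rm BV}$, for every $\varphi$ of bounded variation \cite[Section 2]{ANV}.
\end{example}

\begin{example}[Multidimensional maps]
For a finite family of piecewise expanding maps in the sense of Saussol with the random covering property, (A1)--(A3) hold on the quasi-H\"older space, for every quasi-H\"older $\varphi$ \cite[Section 2]{ANV}.
\end{example}

\begin{example}[Young towers]\label{ex_tower}
Let $\Omega$ be a point. Let $X=\{(y,l):0\le l<\tau(y)\}$ be a tower over a full branch Gibbs--Markov map, where $\tau$ is constant on each branch and has exponential tails. Let $m=\mu$ be the invariant probability of the tower map. Call $\varphi$ dynamically H\"older if it is bounded and $|\varphi(y,l)-\varphi(y',l)|\le C\beta^{s(y,y')}$ for some $\beta<1$, where $s$ is the separation time. If the values of $\tau$ have greatest common divisor $1$, the transfer operator has a spectral gap on the space of functions whose supremum and $\beta^s$-Lipschitz constant on level $l$ are $O(e^{\epsilon l})$, for $\beta$ close to $1$ and $\epsilon$ small \cite{You}. Hence (A1)--(A3) hold for every dynamically H\"older $\varphi$.
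\end{example}

All couplings below are built on the product of the original probability space with a space carrying countably many independent uniform variables. We write $\Prob$ and $\E$ for probability and expectation on this extension. We often use the transfer theorem \cite[Theorem 6.10]{Kal}: if $(A,B)$ takes values in a product of Polish spaces, $A'$ has the law of $A$, and $U$ is uniform and independent of $A'$, then $(A',F(A',U))$ has the law of $(A,B)$ for some measurable $F$.

\section{Spectral results}\label{spectral}

Assume (A1)--(A3) and $\int\varphi\,d\mu=0$. Put $X_k(\uo,x)=\varphi(T^k_{\uo}x)$ and $S_n=\sum_{k<n}X_k$. Correlations decay exponentially by (A2) and (A3), so there is a positive semi-definite matrix $\Sigma^2$ with
\begin{equation}\label{var}
\cov_{\tilde{\mathbb P}\otimes\mu}(S_n)=n\Sigma^2+O(1).
\end{equation}
By a Gaussian walk we mean the partial sums $W_n$ of independent $\mathcal N(0,\Sigma^2)$ vectors.

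\begin{theorem}[Annealed ASIP with optimal rate]\label{main}
Let $\nu\in\mathcal M_\B$, and consider $(S_n)$ under $\tilde{\mathbb P}\otimes\nu$. There are $c,C>0$ such that the following hold.
\begin{enumerate}
\item For each $n\ge1$ there is a coupling with a Gaussian walk such that
$$\E\exp\Big(c\max_{k\le n}|S_k-W_k|\Big)\le Cn.$$
\item There is a coupling with a Gaussian walk such that, almost surely,
$$\limsup_{n\to\infty}\frac{|S_n-W_n|}{\log n}\le C.$$
\item If $\Sigma^2\ne0$, then for every coupling with a Gaussian walk this upper limit is almost surely at least $c$.
\end{enumerate}
\end{theorem}

The upper bounds use only one property of characteristic functions, which we now isolate. Let $(X_k)_{k\ge0}$ be any $\R^d$-valued process, and let $(\Lambda_k)_{k\ge 0}$ be holomorphic functions on $\{z\in\mathbb C^d:|z|<\delta\}$. For an interval $I$ of integers, with $|I|$ elements, put
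$$S_I=\sum_{k\in I}X_k,\qquad\Lambda_I=\sum_{k\in I}\Lambda_k,\qquad\Gamma_I=\nabla^2\Lambda_I(0).$$
Write $S_n=S_{[0,n)}$, and let $\xi_n=(X_k)_{k\ge n}$ be the future of the process. The product $z\cdot w=\sum z_aw_a$ is bilinear. We assume that, for some $K>0$ and $\theta\in(0,1)$:
\begin{enumerate}
\item[(H1)] $|X_k|\le K$, $|\Lambda_k|\le K$, $\Lambda_k$ is real at real points, $\Lambda_k(0)=0$ and $\nabla\Lambda_k(0)=0$;
\item[(H2)] if $j\ge L\ge1$, $I=[j,j+L)$, $I^+=[j+L,j+2L)$, and $t\in\R^d$ with $|t|<\delta$, then
$$\E\Big|\E\Big[e^{it\cdot(S_I+S_{I^+})}-e^{\Lambda_I(it)}e^{it\cdot S_{I^+}}\,\Big|\,\xi_{j+2L}\Big]\Big|\le K\theta^L.$$
\end{enumerate}

\begin{definition}
Fix $\kappa>0$. An interval $I$ is \emph{nondegenerate} if $\Gamma_I\ge\kappa|I|\,\Id$. It is \emph{$\ell$-regular} if $\ell$ divides $|I|$ and all its subintervals of length at least $\ell$ are nondegenerate. The consecutive intervals of length $\ell$ which partition it are then called its \emph{cells}.
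\end{definition}

A \emph{Gaussian family} on a collection of disjoint cells $J$ is a family of independent vectors $N_J$ with laws $\mathcal N(0,\Gamma_J)$. Given such a family, we put $W_k=\sum_{J\subset[0,k)}N_J$.

\begin{theorem}\label{abstract}
Assume (H1) and (H2). There are $c,C>0$, depending only on $d,K,\delta,\theta,\kappa$, such that the following hold.
\begin{enumerate}
\item[(a)] If $[0,n)$ is $\ell$-regular, there is a Gaussian family on its cells, independent of $\xi_n$, with
$$\E\exp\Big(c\max_{k\le n}|S_k-W_k|\Big)\le Cne^{\ell}.$$
\item[(b)] Let $n_j=2^{2^j}$. Suppose that for all $j\ge j_0$ the interval $[n_j,n_{j+1})$ is $\ell_j$-regular, with $\ell_j\le K2^j$. Then there is a Gaussian family on the cells of all these intervals with $\limsup_n|S_n-W_n|/\log n\le C$ almost surely.
\end{enumerate}
\end{theorem}

To apply this theorem, put $P_zf=P(e^{z\cdot\varphi}f)$ for $z\in\mathbb C^d$. By (A3) this is a holomorphic family of operators on $\B$. We recall the standard perturbation result, see \cite[Chapter III]{HH} and \cite[Section 3]{ANV}.

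\begin{lemma}\label{pert}
There are $\delta>0$ and $\theta\in(0,1)$ such that $P_z^n=\lambda(z)^n\Pi_z+Q_z^n$ for $|z|<\delta$ and $n\ge1$, where $\|\Pi_z\|\le C$ and $\|Q_z^n\|\le C\theta^n$. The eigenvalue $\lambda(z)$ is holomorphic, is real for real $z$, and satisfies $|\lambda(z)-1|\le1/2$. The function $\Lambda=\log\lambda$ satisfies $\Lambda(0)=0$, $\nabla\Lambda(0)=0$ and $\nabla^2\Lambda(0)=\Sigma^2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{abstract}]
Let $f=d\nu/dm$ and take $\Lambda_k=\Lambda$, so that (H1) holds. We may use the same $\theta$ in (A2) and Lemma \ref{pert}. The sequence $T^k_{\uo}x$ is a Markov chain, with density $P^kf$ at time $k$. Testing against bounded functions of $\xi_{j+2L}$ and using the Markov property, we see that the left side of (H2) is at most
$$\big\|P_{it}^{2L}P^jf-\lambda(it)^LP_{it}^LP^{j+L}f\big\|_{L^1(m)}.$$
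The operator $P_{it}$ is a contraction of $L^1(m)$, and in particular $|\lambda(it)|\le1$. Since $j\ge L$, replacing $P^jf$ and $P^{j+L}f$ by $h$ costs at most $C\theta^L$. What remains is the norm of $Q_{it}^{2L}h-\lambda(it)^LQ_{it}^Lh$, which is at most $C\theta^L$. This proves (H2).

If $\Sigma^2$ is positive definite, every interval is $1$-regular for a suitable $\kappa$, because $\Gamma_I=|I|\Sigma^2$. Theorem \ref{abstract} then gives (1) and (2). In (2), the finitely many missing increments of $W$ are chosen independently of the rest.

In general, let $\pi$ be the orthogonal projection onto $\ker\Sigma^2$. The previous case applies to $(\Id-\pi)\varphi$, seen as an observable with values in the range of $\Sigma^2$; if this range is trivial we take $W=0$. It remains to bound $\pi S_n$. Let $v\in\ker\Sigma^2$ be a unit vector. By \eqref{var}, $v\cdot S_n$ is bounded in $L^2(\tilde{\mathbb P}\otimes\mu)$. Hence, for all small real $s$,
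$$\E_{\tilde{\mathbb P}\otimes\mu}\,e^{isv\cdot S_n}=\lambda(isv)^n\int\Pi_{isv}h\,dm+O(\theta^n)$$
has real part at least $1/2$ for every $n$. If $\lambda(isv)\ne1$, the Ces\`aro means of the right side would tend to $0$. So $\lambda(isv)=1$, and by analyticity $\lambda(zv)=1$ for all complex $|z|<\delta$. It follows that $\E e^{\pm\delta v\cdot S_n/2}=\int P^n_{\pm\delta v/2}f\,dm\le C$. Using an orthonormal basis of $\ker\Sigma^2$ and H\"older's inequality, we get $\sup_n\E e^{c|\pi S_n|}<\infty$. Therefore $\E\exp(c\max_{k\le n}|\pi S_k|)\le Cn$, and $\limsup|\pi S_n|/\log n\le2/c$ by the Borel--Cantelli lemma. This gives (2), and (1) follows from the Cauchy--Schwarz inequality.

For (3) we use the classical argument on increments, which goes back to B\'artfai \cite{Bar}. Choose a unit vector $v$ with $\sigma^2=v\cdot\Sigma^2v>0$. Put $b=\sup|\varphi|$ and $r=\lfloor\sigma^2\log n/(6b^2)\rfloor$. For large $n$,
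$$\Prob\big(v\cdot(W_{k+r}-W_k)\ge2br\big)\ge e^{-3b^2r/\sigma^2}\ge n^{-1/2}.$$
There are $\lfloor n/r\rfloor$ disjoint windows of length $r$ in $[n,2n)$. By independence and the Borel--Cantelli lemma, almost surely for all large $n$ this event occurs in one of them. Since $|S_{k+r}-S_k|\le br$, we have $|S-W|\ge br/2$ at one end of that window. So the upper limit is at least $\sigma^2/(12b)$.
\end{proof}

\begin{corollary}\label{towers}
The conclusions of Theorem \ref{main} hold, with $\nu=\mu$, for every centred dynamically H\"older observable $\varphi:X\to\R^d$ on a Young tower with exponential tails, mixing or not. In particular they hold for centred H\"older observables of the nonuniformly expanding maps with exponential return times of \cite{CDKM}.
\end{corollary}

\begin{proof}
Let $T$ be the tower map and $p$ the greatest common divisor of the values of $\tau$. On $X'=\{(y,l):p\mid l\}$, the map $T^p$ is a tower map with return time $\tau/p$, and $\varphi'=\sum_{k<p}\varphi\circ T^k$ is centred and dynamically H\"older. Theorem \ref{main} applies to it by Example \ref{ex_tower}. If $x$ has law $\mu$, the first point $x'$ of its orbit in $X'$ has law $\mu(\cdot\,|X')$. Moreover $S_n(x)$ differs by a bounded amount from the $\lfloor n/p\rfloor$-th Birkhoff sum of $\varphi'$ at $x'$. Now write each Gaussian increment as a sum of $p$ iid Gaussian vectors. The intermediate sums have uniformly bounded exponential moments, so (1) and (2) persist. The proof of (3) is unchanged. Finally, a H\"older observable of a nonuniformly expanding map lifts to a dynamically H\"older observable on its tower.
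\end{proof}

\section{Smooth laws attached to the leading eigenvalue}\label{smooth}

In sections \ref{smooth} to \ref{moments} we assume (H1) and (H2), and the letter $T$ denotes the length of an interval. The function $e^{\Lambda_I(it)}$ need not be a characteristic function. We show here that, near $0$, it is exponentially close to the characteristic function of an almost Gaussian density. We write $\hat\rho(t)=\int e^{it\cdot y}\rho(y)\,dy$.

By Cauchy's estimates, the derivatives of any fixed order of $\psi=\Lambda_I/|I|$ are bounded on $\{|z|\le\delta/2\}$, uniformly in $I$. Fix $K_1\ge\kappa$ with $\|\Gamma_I\|\le K_1|I|$ for all $I$. By Taylor's formula, we can fix $\delta_1\in(0,\delta/4)$ such that, for nondegenerate $I$ and real $|s|,|t|\le\delta_1$,
\begin{equation}\label{convex}
\nabla^2\psi(s)\ge\tfrac34\kappa\,\Id,\qquad\Re\,\psi(s+it)\le\psi(s)-\tfrac14\kappa|t|^2.
\end{equation}

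\begin{proposition}\label{laws}
For every $\eta>0$ there are $T_0,c,C>0$ with the following property. To each nondegenerate interval $I$ of length $T\ge T_0$ one can attach a smooth probability density
$$\rho_I(y)=\exp\big(-\tfrac12y\cdot\Gamma_I^{-1}y-R_I(y)\big)$$
on $\R^d$, in such a way that:
\begin{enumerate}
\item $|\nabla R_I(y)|\le\frac CT\big(1+\frac{|y|^2}T\big)$ and $\|\nabla^2R_I(y)\|\le\frac\eta T$ for all $y$;
\item $\int_{|y|>T}\rho_I\le Ce^{-cT}$, and $|\hat\rho_I(t)-e^{\Lambda_I(it)}|\le Ce^{-cT}$ for $|t|\le\delta_1/2$;
\item if $I$ is the disjoint union of nondegenerate intervals $I',I''$ of lengths at least $\max(T_0,T/3)$, then $\|\rho_{I'}*\rho_{I''}-\rho_I\|_{L^1}\le Ce^{-cT}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the saddle point method. Fix a smooth even function $\chi:\R^d\to[0,1]$, equal to $1$ on the ball of radius $1/2$ and vanishing outside the unit ball. Put $\zeta(t)=\chi(t/\delta_1)$. For $y\in\R^d$ write $u=y/T$ and
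$$F(z)=e^{T(\psi(z)-z\cdot u)},\qquad p_I(y)=(2\pi)^{-d}\int\zeta(t)F(it)\,dt.$$
Then $p_I$ is a real Schwartz function with $\hat p_I(t)=\zeta(t)e^{\Lambda_I(it)}$. In particular $\int p_I=1$.

\emph{Step 1: shifting the contour.} Let $s$ be real, with $|s|\le\delta_1$ and $\psi(s)\le s\cdot u$. By convexity, $\psi(rs)\le rs\cdot u$ for $r\in[0,1]$. The Cauchy--Riemann equations and an integration by parts give
$$\frac d{dr}\int\zeta(t)F(rs+it)\,dt=i\int(s\cdot\nabla\zeta(t))F(rs+it)\,dt.$$
On the support of $\nabla\zeta$ we have $|F(rs+it)|\le e^{-\kappa\delta_1^2T/16}$, by \eqref{convex}. Hence, uniformly in $y$ and in such $s$,
\begin{equation}\label{shift}
p_I(y)=(2\pi)^{-d}\int\zeta(t)F(s+it)\,dt+O(e^{-cT}).
\end{equation}

\emph{Step 2: the central region.} Let $|u|\le\epsilon_0:=\min(1,\kappa\delta_1/2)$. By \eqref{convex}, the function $\psi(s)-s\cdot u$ attains its minimum over $\{|s|\le\delta_1\}$ at a unique interior point $s(u)$, where $\nabla\psi(s(u))=u$. Call the minimum $-\psi^*(u)$; it is at most $0$. The map $s(\cdot)=\nabla\psi^*$ is smooth, with uniformly bounded first and second derivatives. Therefore
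$$b(u):=\psi^*(u)-\tfrac12u\cdot(\nabla^2\psi(0))^{-1}u$$
satisfies $\|\nabla^kb(u)\|\le C|u|^{3-k}$ for $k=0,1,2$. Put $\Psi(s,t)=\psi(s+it)-\psi(s)-it\cdot\nabla\psi(s)$. Then \eqref{shift} reads
\begin{equation}\label{saddle}
p_I(y)=T^{-d/2}a(u)e^{-T\psi^*(u)}+O(e^{-cT}),\qquad a(u)=\frac{T^{d/2}}{(2\pi)^d}\int\zeta(t)e^{T\Psi(s(u),t)}dt.
\end{equation}
The function $a$ is real. We have $\Re\Psi\le-\kappa|t|^2/4$, and the first two derivatives of $\Psi$ in $s$ are $O(|t|^2)$. So $a$ and its first two derivatives are bounded by
$$CT^{d/2}\int(1+T|t|^2)^2e^{-\kappa T|t|^2/4}dt\le C.$$
Also $|e^{T\Psi(s,t)}-e^{-Tt\cdot\nabla^2\psi(s)t/2}|\le CT|t|^3e^{-\kappa T|t|^2/4}$, which gives
$$a(u)=(2\pi)^{-d/2}\big(\det\nabla^2\psi(s(u))\big)^{-1/2}+O(T^{-1/2}).$$
Thus, for $T_0$ large, $a\ge c$ and $\log a$ is uniformly bounded in $C^2$.

\emph{Step 3: a positive density.} For $\epsilon\in(0,\epsilon_0)$ define, on all of $\R^d$,
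$$\tilde R(y)=\chi(u/\epsilon)\Big(Tb(u)-\log\frac{a(u)}{a(0)}\Big),\qquad\tilde\rho(y)=T^{-d/2}a(0)\,e^{-\frac12y\cdot\Gamma_I^{-1}y-\tilde R(y)}.$$
By Step 2, with $C$ independent of $\epsilon$,
$$|\tilde R|\le C\Big(1+\frac{\epsilon|y|^2}T\Big),\qquad|\nabla\tilde R|\le\frac CT\Big(1+\frac{|y|^2}T\Big),\qquad\|\nabla^2\tilde R\|\le\frac CT\Big(\epsilon+\frac1{\epsilon T}\Big).$$
Fix $\epsilon$ small and then $T_0$ large, so that $\|\nabla^2\tilde R\|\le\eta/T$ and
\begin{equation}\label{tail}
\tilde\rho(y)\le CT^{-d/2}e^{-|y|^2/(4K_1T)}.
\end{equation}
By \eqref{saddle}, $|p_I-\tilde\rho|\le Ce^{-cT}$ on $\{|y|\le\epsilon T/2\}$.

\emph{Step 4: the outer region.} Let $|u|>\epsilon/2$. Take $s=\epsilon'u/|u|$, where $\epsilon'\in(0,\delta_1)$ is fixed so small that $\psi(s)\le\epsilon\epsilon'/4$. Then $\psi(s)-s\cdot u\le-\epsilon\epsilon'/4$, and \eqref{shift} gives $|p_I(y)|\le Ce^{-cT}$. Integrating by parts in the definition of $p_I$ gives also $|p_I(y)|\le C(T/|y|)^{2d+2}$. The geometric mean of these two bounds has integral at most $Ce^{-cT}$ over $\{|y|>\epsilon T/2\}$. Together with Step 3, this shows that $\|p_I-\tilde\rho\|_{L^1}\le Ce^{-cT}$.

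\emph{Step 5: conclusion.} Increase $T_0$ so that $\int\tilde\rho\ge1/2$, and put $\rho_I=\tilde\rho/\int\tilde\rho$. Then $R_I-\tilde R$ is constant and $\|\rho_I-p_I\|_{L^1}\le Ce^{-cT}$. With \eqref{tail}, this proves (1) and (2). For (3), it is enough to bound $p_{I'}*p_{I''}-p_I$ in $L^1$. Its Fourier transform $(\zeta^2-\zeta)e^{\Lambda_I(it)}$ is supported in $\{\delta_1/2\le|t|\le\delta_1\}$. By \eqref{convex}, the derivatives of order at most $d+1$ of this transform are $O(T^{d+1}e^{-\kappa\delta_1^2T/16})$. Hence $|p_{I'}*p_{I''}-p_I|(y)\le Ce^{-cT}(1+|y|)^{-d-1}$, and (3) follows.
\end{proof}

From now on $\eta$ is fixed so small that
\begin{equation}\label{eta}
12K_1\eta\le1\qquad\text{and}\qquad\beta:=\Big(1-\frac\kappa{3K_1}\Big)^{1/2}+\frac{12K_1^2\eta}\kappa\Big(\frac{3K_1}\kappa\Big)^{1/2}<1.
\end{equation}

\section{Reduction to independent summands}\label{independent}

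Fix an integer $L\ge T_0$, and put $I_k=[kL,(k+1)L)$ and $B_k=S_{I_k}$. Let $G$ be a $\mathcal N(0,L\,\Id)$ vector independent of the process. The next lemma says that an independent summand can be split off from a smoothed sum of two blocks, leaving a smoothed single block.

\begin{lemma}\label{split}
Let $k\ge1$, with $I_k$ nondegenerate, and put $\xi=\xi_{(k+2)L}$. Let $Z$ have density $\rho_{I_k}$ and be independent of the process and of $G$. Let $q(\cdot|\xi)$ and $q'(\cdot|\xi)$ be the conditional densities, given $\xi$, of
$$V=B_k+B_{k+1}+G\qquad\text{and}\qquad V'=Z+B_{k+1}+G.$$
Then $\E\int|q(y|\xi)-q'(y|\xi)|\,dy\le Ce^{-cL}$.
\end{lemma}

\begin{proof}
By Fourier inversion, for every $y$,
$$\E|q(y|\xi)-q'(y|\xi)|\le\int e^{-L|t|^2/2}\,\E\Big|\E\big[e^{it\cdot(B_k+B_{k+1})}-\hat\rho_{I_k}(t)e^{it\cdot B_{k+1}}\,\big|\,\xi\big]\Big|\,dt.$$
The integral over $|t|\le\delta_1/2$ is at most $Ce^{-cL}$, by (H2) and Proposition \ref{laws}(2). So is the integral over $|t|>\delta_1/2$, because of the Gaussian factor. We integrate this bound over the ball $|y|\le(2K+2)L$, whose volume is $CL^d$. The complement of the ball contributes at most $2\Prob(|G|>L)+\Prob(|Z|>L)\le Ce^{-cL}$.
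\end{proof}

\begin{proposition}\label{carry}
Suppose that $I_1,\ldots,I_M$ are nondegenerate. There are independent vectors $Z_1,\ldots,Z_M$ with densities $\rho_{I_1},\ldots,\rho_{I_M}$, jointly independent of $\xi_{(M+2)L}$, such that
$$\Prob\Big(\max_{k\le M}\Big|S_{(k+1)L}-\sum_{i=1}^kZ_i\Big|>(3K+2)L\Big)\le CMe^{-cL}.$$
\end{proposition}

\begin{proof}
We construct the $Z_k$ inductively, together with remainders $w_1,\ldots,w_{M+1}$, so that:
\begin{enumerate}
\item[(i)] $(w_k,\xi_{(k+1)L})$ has the law of $(B_k+G,\xi_{(k+1)L})$;
\item[(ii)] $Z_1,\ldots,Z_{k-1}$ and the pair $(w_k,\xi_{(k+1)L})$ are mutually independent.
\end{enumerate}
Start with $w_1=B_1+G$. Suppose that (i) and (ii) hold for some $k\le M$, and use the notation of Lemma \ref{split}. Since $B_{k+1}$ and $\xi$ are functions of $\xi_{(k+1)L}$, the pair $(w_k+B_{k+1},\xi)$ has the law of $(V,\xi)$. Given $\xi$, couple $q(\cdot|\xi)$ and $q'(\cdot|\xi)$ maximally, and then draw $(Z,B_{k+1}+G)$ from its conditional law given $(V',\xi)$. By transfer, we obtain a pair $(Z_k,w_{k+1})$ which is a function of $(w_k+B_{k+1},\xi)$ and of a new uniform variable. The triple $(Z_k,w_{k+1},\xi)$ has exactly the law of $(Z,B_{k+1}+G,\xi)$, and
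\begin{equation}\label{step}
\Prob\big(w_k+B_{k+1}\ne Z_k+w_{k+1}\big)\le Ce^{-cL}.
\end{equation}
So (i) holds at rank $k+1$, and $Z_k$ is independent of $(w_{k+1},\xi)$. The triple is a function of $(w_k,\xi_{(k+1)L})$ and the new uniform variable, so it is independent of $(Z_1,\ldots,Z_{k-1})$. This gives (ii) at rank $k+1$.

By \eqref{step} and (i), outside an event of probability at most $CMe^{-cL}$ we have $w_k+B_{k+1}=Z_k+w_{k+1}$ and $|w_{k+1}|\le(K+1)L$ for all $k\le M$, and also $|G|\le L$. Summing the equalities gives
$$S_{(k+1)L}-\sum_{i=1}^kZ_i=B_0-B_{k+1}-G+w_{k+1},$$
whose norm is at most $(3K+2)L$.
\end{proof}

\section{Dyadic coupling via Langevin diffusions}\label{dyadic}

We first describe one step of the scheme.

\begin{lemma}\label{langevin}
Let $\alpha>0$, let $H\ge2\alpha\,\Id$ be a symmetric matrix, and let $R:\R^d\to\R$ be smooth with $\|\nabla^2R\|\le\alpha$. Let $(g_r)_{r\in\R}$ be the stationary solution of $dg_r=-Hg_r\,dr+\sqrt2\,d\mathsf B_r$, where $\mathsf B$ is a Brownian motion, so that $g_r$ has law $\mathcal N(0,H^{-1})$. There is a measurable function $u$ of the path $g$, with density proportional to $\exp(-\frac12u\cdot Hu-R(u))$, such that
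$$|u-g_0|\le\int_{-\infty}^0e^{\alpha r}|\nabla R(g_r)|\,dr.$$
If $R$ depends measurably on a parameter, $u$ is jointly measurable.
\end{lemma}

\begin{proof}
The integral is almost surely finite, since $\nabla R$ grows at most linearly. Consider the ordinary differential equation $\dot D=-HD-\nabla R(g_r+D)$. Since $H+\nabla^2R\ge\alpha\,\Id$, the distance between two solutions decreases at least at the exponential rate $\alpha$, and each solution satisfies
$$D\cdot\dot D\le-\alpha|D|^2+|D|\,|\nabla R(g_r)|.$$
Let $D^s$ be the solution which vanishes at time $-s$. For $s'>s>0$, these two facts give
$$|D^s_0|\le\int_{-s}^0e^{\alpha r}|\nabla R(g_r)|\,dr,\qquad|D^{s'}_0-D^s_0|\le\int_{-s'}^{-s}e^{\alpha r}|\nabla R(g_r)|\,dr.$$
Thus $u=g_0+\lim_{s\to\infty}D^s_0$ exists, is measurable, and satisfies the stated bound.

The process $g+D^s$ solves the Langevin equation $dv=-(Hv+\nabla R(v))\,dr+\sqrt2\,d\mathsf B_r$, for which the required law is invariant. Compare it with the solution started at time $-s$ from an independent point having this law. At time $0$, their expected distance is $O(e^{-\alpha s})$. Hence $u$ has the required law.
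\end{proof}

\begin{proposition}\label{kmt}
Suppose that every interval which is a union of some of $I_1,\ldots,I_M$ is nondegenerate. Then independent vectors $Z_k$ with densities $\rho_{I_k}$ can be coupled with independent vectors $Y_k$ with laws $\mathcal N(0,\Gamma_{I_k})$, $1\le k\le M$, so that
$$\Prob\Big(\max_{k\le M}\Big|\sum_{i=1}^k(Z_i-Y_i)\Big|>L\Big)\le CM^2e^{-cL}.$$
\end{proposition}

\begin{proof}
Form a binary tree with root $I_*=I_1\cup\cdots\cup I_M$ and leaves $I_k$. A node $I$ made of $r\ge2$ blocks has a left child $I'$, made of its first $\lfloor r/2\rfloor$ blocks, and a right child $I''=I\setminus I'$. Each child has length at least $|I|/3$, and a leaf has at most $1+\log_2M$ ancestors.

\emph{Step 1: the construction.} Let $I$ be an internal node, of length $T$. A pair of vectors with sum $y$ can be written uniquely as
$$\big(\Gamma_{I'}\Gamma_I^{-1}y+u,\ \Gamma_{I''}\Gamma_I^{-1}y-u\big).$$
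If the pair has density $\rho_{I'}\otimes\rho_{I''}$, the conditional density of $u$ given $y$ is proportional to $\exp(-\frac12u\cdot Hu-R^y(u))$, where
$$H=\Gamma_{I'}^{-1}+\Gamma_{I''}^{-1},\qquad R^y(u)=R_{I'}(\Gamma_{I'}\Gamma_I^{-1}y+u)+R_{I''}(\Gamma_{I''}\Gamma_I^{-1}y-u).$$
If the pair has law $\mathcal N(0,\Gamma_{I'})\otimes\mathcal N(0,\Gamma_{I''})$, then $u$ is independent of $y$, with law $\mathcal N(0,H^{-1})$. Put $\alpha=1/(2K_1T)$. Then $H\ge2\alpha\,\Id$, and $\|\nabla^2R^y\|\le6\eta/T\le\alpha$ by \eqref{eta}. So Lemma \ref{langevin} applies.

Attach independent processes $g^I$, as in that lemma, to the internal nodes. Take one more independent process $g^*$, with $H=\Gamma_{I_*}^{-1}$ and $\alpha=1/(2K_1|I_*|)$. The lemma, applied to $g^*$ and $R_{I_*}$, gives a vector $Z_{I_*}$ with density $\rho_{I_*}$. Put $Y_{I_*}=g_0^*$ and $e_*=Z_{I_*}-Y_{I_*}$. Once $Z_I$ and $Y_I$ are defined at an internal node, let $u_I$ be given by the lemma for $g^I$ and $R^{Z_I}$. Put $e_I=u_I-g^I_0$ and
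\begin{align*}
Z_{I'}&=\Gamma_{I'}\Gamma_I^{-1}Z_I+u_I,&Z_{I''}&=Z_I-Z_{I'},\\
Y_{I'}&=\Gamma_{I'}\Gamma_I^{-1}Y_I+g_0^I,&Y_{I''}&=Y_I-Y_{I'}.
\end{align*}

The vectors $Y_k=Y_{I_k}$ are independent with the required laws. The kernel which splits $Z_I$ sends $\rho_{I'}*\rho_{I''}$ to $\rho_{I'}\otimes\rho_{I''}$. Split the nodes one at a time, and recall that Markov kernels contract total variation. By Proposition \ref{laws}(3), the law of $(Z_{I_k})_{k\le M}$ is within $CMe^{-cL}$ of $\bigotimes_k\rho_{I_k}$ in total variation. So there is a family $(Z_k)$ with exactly this product law which equals $(Z_{I_k})$ outside an event of probability at most $CMe^{-cL}$. It remains to bound $D_k=\sum_{i\le k}(Z_{I_i}-Y_{I_i})$.

\emph{Step 2: only one branch matters.} Let $A=I_1\cup\cdots\cup I_k$. Products of the matrices $\Gamma_{\rm child}\Gamma_{\rm parent}^{-1}$ along a branch telescope, so the recursion gives
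$$D_k=\Gamma_A\Gamma_{I_*}^{-1}e_*+\sum_{I\text{ internal}}\big(\Gamma_{A\cap I'}\Gamma_{I'}^{-1}-\Gamma_{A\cap I''}\Gamma_{I''}^{-1}\big)e_I.$$
All these matrices have norm at most $2K_1/\kappa$. The coefficient of $e_I$ vanishes if $I\subset A$ or $I\cap A=\emptyset$, and otherwise $I$ is an ancestor of $I_k$. Hence
\begin{equation}\label{branch}
|D_k|\le C\Big(|e_*|+\sum_{I\supsetneq I_k}|e_I|\Big).
\end{equation}

\emph{Step 3: domination by independent variables.} For any node put $q_I=Z_I\cdot\Gamma_I^{-1}Z_I$, so that $|Z_I|^2\le K_1|I|q_I$. For an internal node of length $T$ put
$$\Theta_I=1+\frac1T\Big(|g_0^I|^2+\int_{-\infty}^0\alpha e^{\alpha r}|g_r^I|^2dr\Big),$$
and define $\Theta_*$ from $g^*$ in the same way. These variables are independent. Since $H^{-1}\le K_1T\,\Id$, Jensen's inequality gives $\E e^{c\Theta}\le2$ for each of them, if $c$ is small.

The gradient bound in Proposition \ref{laws}(1) gives $|\nabla R^y(u)|\le\frac CT\big(1+\frac{|y|^2+|u|^2}T\big)$. By Lemma \ref{langevin},
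\begin{equation}\label{err}
|e_I|\le C(q_I+\Theta_I).
\end{equation}
The Hessian bound, with the gradient bound at $0$, gives $|\nabla R^y(u)|\le\frac6T\big(C+\frac{K_1\eta}\kappa|y|+\eta|u|\big)$. By the same lemma,
\begin{equation}\label{lin}
|u_I|\le\frac{12K_1^2\eta}\kappa|Z_I|+C(T\Theta_I)^{1/2}.
\end{equation}
At the root, the same two bounds give $|e_*|+q_{I_*}\le C\Theta_*$.

Let $J$ be a child of $I$. Both children are nondegenerate, so
$$\frac{\kappa T}3\,\Id\le\Gamma_J\le\Big(1-\frac\kappa{3K_1}\Big)\Gamma_I.$$
Since $Z_J=\Gamma_J\Gamma_I^{-1}Z_I\pm u_I$, we deduce from \eqref{lin} and \eqref{eta} that
$$q_J^{1/2}\le\Big(1-\frac\kappa{3K_1}\Big)^{1/2}q_I^{1/2}+\Big(\frac3{\kappa T}\Big)^{1/2}|u_I|\le\beta q_I^{1/2}+C\Theta_I^{1/2}.$$
By convexity of the square, $q_J\le\beta q_I+C\Theta_I$. Sum this inequality along the branch leading to $I_k$. As $\beta<1$, \eqref{branch} and \eqref{err} give
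$$|D_k|\le C\Big(\Theta_*+\sum_{I\supsetneq I_k}\Theta_I\Big).$$
The right side has at most $2+\log_2M$ independent terms, so $\E e^{c|D_k|}\le4M$. Markov's inequality and a union bound over $k$ finish the proof.
\end{proof}

\section{Exponential moments and almost sure approximation}\label{moments}

The couplings built so far depend on $L$, that is, on the size of the error one is willing to accept. The next lemma removes this dependence. Its idea, that expansion allows one to complete an almost perfect matching at small cost, is familiar for graphs; see for instance \cite{LN}. We use two classical results.

The first is Kantorovich duality \cite[Theorem 5.10]{Vil}. For two probabilities $\pi_1,\pi_2$ on Polish spaces and a lower semi-continuous cost $\mathsf c$ with values in $[0,\infty]$, the minimal expected cost of a coupling is attained. It equals the supremum of $\int f\,d\pi_1-\int g\,d\pi_2$ over bounded continuous $f,g$ with $f(x)-g(y)\le\mathsf c(x,y)$.

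The second is the Gaussian isoperimetric inequality \cite{Bor}. If a Borel set has standard Gaussian measure at least $p$, its closed Euclidean $r$-neighbourhood has measure at least $\Phi(\Phi^{-1}(p)+r)$, where $\Phi$ is the normal distribution function.

\begin{lemma}\label{upgrade}
Let $E$ be a finite-dimensional normed space and let $\sigma,A\ge1$. Let $\gamma$ be the image of the standard Gaussian measure of a Euclidean space by a linear map into $E$ of norm at most $\sigma$. Let $U$ be a random vector in $E$ and $\xi$ a random element of a Polish space. Suppose that for each integer $r\ge0$ there is $V_r$ with law $\gamma$, independent of $\xi$, such that
$$\Prob(\|U-V_r\|>r)\le Ae^{-2r}.$$
Then there is $V$ with law $\gamma$, independent of $\xi$, such that $\E e^{\|U-V\|/2}\le C(\sigma A)^{1/2}$, where $C$ is universal.
\end{lemma}

\begin{proof}
Put $A(\xi)=1+\sum_{r\ge0}e^r\,\Prob(\|U-V_r\|>r\,|\,\xi)$, so that $\E A(\xi)\le3A$. Let $\pi_\xi$ be the conditional law of $U$. For closed $F\subset E$, let $F^r$ be its closed $r$-neighbourhood. The conditional law of each $V_r$ is $\gamma$. So, for almost every $\xi$, all closed $F$ and all integers $r\ge0$,
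$$\pi_\xi(F)\le\gamma(F^r)+A(\xi)e^{-r}.$$
Fix such a $\xi$, with $A(\xi)<\infty$. For $p\in(0,1)$ put $\bar p=\min(p,1-p)$ and $r=r(p)=\lceil\log(4\sigma A(\xi)/\bar p)\rceil$. If $\pi_\xi(F)\ge p$, then $\gamma(F^r)\ge p-\bar p/(4\sigma)$. Since $(\Phi^{-1})'(x)\le2/\min(x,1-x)$, we have
$$\Phi^{-1}(p)-\Phi^{-1}\big(p-\bar p/(4\sigma)\big)\le1/\sigma.$$
The isoperimetric inequality, applied to the preimage of $F^r$, therefore gives
\begin{equation}\label{hall}
\pi_\xi(F)\ge p\quad\Longrightarrow\quad\gamma(F^{r(p)+1})\ge p.
\end{equation}

Let $f,g$ be bounded and continuous on $E$, with $f(u)-g(v)\le e^{\|u-v\|/2}$. Put $f^*(p)=\sup\{s:\pi_\xi(f\ge s)\ge p\}$ and $g^*(p)=\sup\{s:\gamma(g\ge s)\ge p\}$. Applying \eqref{hall} to $F=\{f\ge f^*(p)\}$ gives $g^*(p)\ge f^*(p)-e^{(r(p)+1)/2}$. Integrating over $p$,
\begin{equation}\label{dual}
\int f\,d\pi_\xi-\int g\,d\gamma\le e\int_0^1\Big(\frac{4\sigma A(\xi)}{\bar p}\Big)^{1/2}dp\le C(\sigma A(\xi))^{1/2}.
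\end{equation}
Now transport the law of $(U,\xi)$ to the product of $\gamma$ and the law of $\xi$. Let the cost of moving $(u,\xi)$ to $(v,\xi')$ be $e^{\|u-v\|/2}$ if $\xi=\xi'$, and $+\infty$ otherwise. For any admissible pair in the dual problem, we can apply \eqref{dual} to $f(\cdot,\xi)$ and $g(\cdot,\xi)$ and take expectations. So the dual value is at most $C(\sigma A)^{1/2}$. An optimal coupling and the transfer theorem provide $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract}(a)]
Write $\Delta=\max_{k\le n}|S_k-W_k|$. Let $L\ge T_0$ be a multiple of $\ell$, and put $M=\lfloor n/L\rfloor-2$. If $M\ge1$, take $Z_1,\ldots,Z_M$ from Proposition \ref{carry}. By transfer, construct the vectors $Y_k$ of Proposition \ref{kmt}, and then a Gaussian family with $\sum_{J\subset I_k}N_J=Y_k$ for $1\le k\le M$, as functions of $(Z_k)$ and of new uniform variables. Since $(M+2)L\le n$, this family is independent of $\xi_n$. If $M\le0$, take a Gaussian family independent of the whole process.

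Over any time interval of length at most $3L$, the increment of $S$ is at most $3KL$. The increment of $W$ is centred Gaussian with covariance at most $4K_1L\,\Id$. So all such increments of $W$ are at most $L$, outside an event of probability $Cn^2e^{-cL}$. If $M\le0$, then $n<3L$ and this bounds $\Delta$. If $M\ge1$, every time in $[0,n]$ is within $2L$ of some $(k+1)L$ with $1\le k\le M$, and $W_{(k+1)L}=W_L+Y_1+\cdots+Y_k$. The two propositions then apply. In both cases,
$$\Prob(\Delta>C_1L)\le Cn^2e^{-c_1L},$$
where we may assume $c_1\le1$.

Given $x\ge0$, let $L$ be the largest multiple of $\ell$ with $C_1L\le x$. We obtain a Gaussian family, independent of $\xi_n$ but depending on $x$, such that
$$\Prob(\Delta>x)\le Cn^2e^\ell e^{-c_2x},\qquad c_2=c_1/C_1.$$
If $L<T_0$, this bound holds trivially once $C\ge e^{T_0}$.

Apply Lemma \ref{upgrade} to $U=(S_k)_{k\le n}$ and $\xi=\xi_n$, where $\gamma$ is the law of $(W_k)_{k\le n}$ and the norm is $\frac{c_2}2\max_k|\cdot|$. We can take $A=Cn^2e^\ell$. Since $\cov(W_k)\le K_1n\,\Id$, we can take $\sigma=C\sqrt n$. This gives a Gaussian family independent of $\xi_n$ with $\E e^{c_2\Delta/4}\le Cn^{5/4}e^{\ell/2}$. Jensen's inequality gives (a) with $c=c_2/8$.
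\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract}(b)]
The use of doubly exponential time intervals is standard in the independent case. Here we must also check that the Gaussian families on different intervals are independent.

Each shifted process $(X_{n_j+k})_{k\ge0}$ satisfies (H1) and (H2) with the same constants. By (a) and transfer, for $j\ge j_0$ there is a Gaussian family $\mathcal G_j$ on the cells of $[n_j,n_{j+1})$ with the following properties. It is a function of $\xi_{n_j}$ and of a uniform variable $U_j$, it is independent of $\xi_{n_{j+1}}$, and the error
$$\Delta_j=\max_{n_j\le k\le n_{j+1}}\big|(S_k-S_{n_j})-(W_k-W_{n_j})\big|$$
satisfies $\E e^{c\Delta_j}\le Cn_{j+1}e^{\ell_j}\le e^{C2^j}$. We take the $U_j$ independent of each other and of the process. Then $\mathcal G_j$ is independent of $(\xi_{n_{j+1}},U_{j+1},U_{j+2},\ldots)$, and all the later families are functions of these variables. So the $\mathcal G_j$ are mutually independent.

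By the Borel--Cantelli lemma, almost surely $\Delta_j\le C2^j$ for all large $j$. For $n_j\le n<n_{j+1}$ we have $2^j\le\log_2n$, and so
$$|S_n-W_n|\le Kn_{j_0}+\sum_{i=j_0}^j\Delta_i\le C\log n+O(1)$$
almost surely.
\end{proof}

\section{Quenched ASIP for uniformly mixing systems}\label{sec_quenched}

We return to the setting of section \ref{framework}, and now fix the sequence $\uo$. We assume (A1), (A3) and, in place of (A2):
\begin{enumerate}
\item[(Q)] the operators $P_\omega$ are uniformly bounded on $\B$, and there are $C>0$ and $\theta\in(0,1)$ such that $\|P_{\omega_n}\cdots P_{\omega_1}g\|\le C\theta^n\|g\|$ for all $\uo$, all $n$ and all $g\in\B^\circ:=\{g\in\B:\int g\,dm=0\}$.
\end{enumerate}

\begin{example}
Condition (Q) holds on BV for the maps $x\mapsto\beta_\omega x\bmod1$ with integers $\beta_\omega\ge2$, considered in \cite[Section 7]{ANV}, since each $P_\omega$ divides the variation by at least $2$. It also holds for a finite family of Lasota--Yorke maps with $\inf|T_\omega'|>1$, provided each non-trivial interval is mapped onto $[0,1]$ by all compositions of some length. See \cite[Sections 2 and 4]{DoH} for this and for multidimensional examples.
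\end{example}

Fix $\nu\in\mathcal M_\B$, with density $f$. Write $P^{j,k}=P_{\omega_k}\cdots P_{\omega_{j+1}}$ and
$$h_k=P^{0,k}f,\qquad\varphi_k=\varphi-\int\varphi h_k\,dm,\qquad\bar X_k=\varphi_k\circ T^k_{\uo}.$$
The process $(\bar X_k)$ is centred on $(X,\nu)$. We denote its sums by $\bar S_I$ and $\bar S_n$, and put $V_I(\uo)=\cov_\nu(\bar S_I)$. The densities $h_k$ are uniformly bounded in $\B$, by (Q) and the identity
$$h_k-1=P^{0,k}(f-1)+\sum_{j=1}^kP^{j,k}(P_{\omega_j}1-1).$$
We show in Lemma \ref{conc} that $\frac1nV_{[0,n)}$ converges almost surely to a constant matrix $\Sigma_q^2$.

\begin{theorem}[Quenched ASIP]\label{quenched}
Assume (A1), (A3), (Q), and that $\Sigma_q^2$ is positive definite. For $\tilde{\mathbb P}$-almost every $\uo$ there is, on an extension of $(X,\nu)$, a centred Gaussian process $(W_n)$ with independent increments such that
$$\cov(W_n)=\cov_\nu(\bar S_n)+O(\log n)\qquad\text{and}\qquad\bar S_n=W_n+O(\log n)\quad\text{almost surely}.$$
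If $d=1$, there is a standard Brownian motion $\mathsf B$ with $\bar S_n=\mathsf B(\operatorname{Var}_\nu\bar S_n)+O(\log n)$ almost surely.
\end{theorem}

The first lemma is a form of the complex sequential Perron--Frobenius theorem; compare \cite{HK,DFGV2,DoH}. We include a proof of the version we need.

\begin{lemma}\label{seq}
For every $\uo$, the process $(\bar X_k)$ satisfies (H1) and (H2) for suitable functions $\Lambda_k$, and $\|\Gamma_I-V_I\|\le C$ for all $I$. The constants do not depend on $\uo$.
\end{lemma}

\begin{proof}
On $\B^\circ$, the norms $\|g\|_k=\sup_{r\ge0}\theta^{-r}\|P^{k,k+r}g\|$ are uniformly equivalent to $\|\cdot\|$, and $\|P_{\omega_{k+1}}g\|_{k+1}\le\theta\|g\|_k$. Let $P_{k,z}=P_{\omega_{k+1}}(e^{z\cdot\varphi_k}\,\cdot\,)$ and $P_z^{j,k}=P_{k-1,z}\cdots P_{j,z}$. For $s\in\mathbb C$ and $g\in\B^\circ$ write
$$P_{k,z}(sh_k+g)=(a_ks+b_kg)\,h_{k+1}+(sv_k+D_kg),$$
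where the last bracket lies in $\B^\circ$. The scalar $a_k$, the functional $b_k$, the vector $v_k$ and the operator $D_k$ are holomorphic in $z$. In the norms just defined, uniformly in $k$,
$$a_k=1+O(|z|^2),\qquad\|b_k\|+\|v_k\|=O(|z|),\qquad\|D_k\|\le\theta+O(|z|).$$
In particular $\|P_z^{j,k}\|\le Ce^{C|z|(k-j)}$ for $|z|\le1$.

Fix $\theta_1\in(\theta,1)$. For small $|z|$, the map $F_k(u)=(b_k+uD_k)/(a_k+uv_k)$ is a $\theta_1$-contraction from the dual unit ball of $\|\cdot\|_{k+1}$ to that of $\|\cdot\|_k$. So the functionals $u_k=\lim_{r\to\infty}F_k\circ\cdots\circ F_{k+r}(0)$ exist, are holomorphic in $z$, and satisfy $u_k=F_k(u_{k+1})$. They vanish at $z=0$, so $u_k=O(|z|)$. For real $z$ they take real values on real functions. Put
$$\lambda_k=a_k+u_{k+1}v_k=1+O(|z|^2),\qquad\Lambda_k=\log\lambda_k,\qquad m_k(sh_k+g)=s+u_kg.$$
Then (H1) holds, $m_k(h_k)=1$, and $m_{k+1}P_{k,z}=\lambda_km_k$. An element of $\ker m_k$ has the form $g-(u_kg)h_k$. Its image lies in $\ker m_{k+1}$, and has $\B^\circ$-component $D_kg-(u_kg)v_k$, of norm at most $\theta_1\|g\|_k$ for small $|z|$. Hence $P_z^{k,k+L}$ has norm at most $C\theta_1^L$ on $\ker m_k$.

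For $I=[j,j+L)$, the left side of (H2) is at most
$$\big\|P_{it}^{j+L,j+2L}\big(P_{it}^{j,j+L}h_j-e^{\Lambda_I(it)}h_{j+L}\big)\big\|_{L^1(m)}.$$
The inner bracket lies in $\ker m_{j+L}$ and has norm at most $Ce^{C|t|L}$. So the expression is at most $C\theta_1^Le^{C\delta L}$, which proves (H2) for small $\delta$.

Finally, for $I=[j,k)$ write $P_z^{j,k}h_j=s(z)h_k+g(z)$ with $g(z)\in\B^\circ$. Then $s(z)=\int e^{z\cdot\bar S_I}d\nu$, and applying $m_k$ gives $e^{\Lambda_I(z)}=s(z)+u_k(z)g(z)$. Both $u_k$ and $g$ vanish at $0$. Their first derivatives at $0$ are uniformly bounded; for $g$ this follows from (Q) and $\nabla g(0)=\sum_{i\in I}P^{i,k}(\varphi_ih_i)$. Taking Hessians at $0$ gives $\Gamma_I=V_I+O(1)$.
\end{proof}

\begin{lemma}\label{conc}
There is a matrix $\Sigma^2_q$ such that, for every $\epsilon>0$ and every interval $I$,
$$\tilde{\mathbb P}\Big(\big\|V_I-|I|\Sigma_q^2\big\|>\epsilon|I|\Big)\le C_\epsilon e^{-c_\epsilon|I|}.$$
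\end{lemma}

\begin{proof}
The covariance of $\bar X_k$ and $\bar X_{k+r}$ is the matrix $C_{k,r}=\int P^{k,k+r}(\varphi_kh_k)\,\varphi^{\top}dm$, and $\|C_{k,r}\|\le C\theta^r$. The components of $\varphi_kh_k$ lie in $\B^\circ$, and are Lipschitz functions of $h_k$ on bounded sets of densities. Suppose that the density at a time $i\le k$ is replaced by another probability density, bounded in $\B$. By (Q), $h_k$ changes by $O(\theta^{k-i})$, and so $C_{k,r}$ changes by $O(\theta^{k-i+r})$.

Now $C_{k+1,r}(\uo)$ is the value of $C_{k,r}$ for the shifted sequence, with initial density $h_1$ in place of $f$. Hence $\E_{\tilde{\mathbb P}}C_{k+1,r}-\E_{\tilde{\mathbb P}}C_{k,r}=O(\theta^{k+r})$. So $\E_{\tilde{\mathbb P}}C_{k,r}=C_r+O(\theta^{k+r})$ for some matrices $C_r=O(\theta^r)$. Summing, we get
$$\E_{\tilde{\mathbb P}}V_I=|I|\Sigma_q^2+O(1),\qquad\Sigma_q^2=C_0+\sum_{r\ge1}(C_r+C_r^\top).$$

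Changing one coordinate $\omega_i$ changes $C_{k,r}$ by $O(\theta^{k-i+r})$ if $i\le k$, by $O(\theta^r)$ if $k<i\le k+r$, and not at all if $i>k+r$. So it changes each entry of $V_I$ by at most $d_i=C\theta^{{\rm dist}(i,I)}$, and $\sum_id_i^2\le C|I|$. Also, $V_I$ depends on finitely many coordinates. By McDiarmid's inequality \cite{McD}, each entry deviates from its mean by more than $x$ with probability at most $2\exp(-2x^2/\sum_id_i^2)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quenched}]
Let $3\kappa$ be the smallest eigenvalue of $\Sigma_q^2$. Put $\ell_j=2^{j+s}$, where $s$ is a large integer. For large $j$, $\ell_j$ divides $n_{j+1}-n_j$. By Lemma \ref{conc}, the probability that $V_I\ge2\kappa|I|\,\Id$ fails for some $I\subset[n_j,n_{j+1})$ with $|I|\ge\ell_j$ is at most $Cn_{j+1}^2e^{-c\ell_j}$. This is summable in $j$ if $s$ is large enough. By the Borel--Cantelli lemma and Lemma \ref{seq}, for almost every $\uo$ the interval $[n_j,n_{j+1})$ is $\ell_j$-regular for all $j\ge j_0(\uo)$.

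Increase $K$ so that $K\ge2^s$. Theorem \ref{abstract}(b) gives $\bar S_n=W_n+O(\log n)$ almost surely. The cells contained in $[0,n)$ cover all but $O(\log n)$ of its points, so
$$\cov(W_n)=\Gamma_{[0,n)}+O(\log n)=V_{[0,n)}+O(\log n).$$
If $d=1$, realize $W_n$ as $\mathsf B(\operatorname{Var}W_n)$. Then $W_n-\mathsf B(\operatorname{Var}_\nu\bar S_n)$ is centred Gaussian with variance $O(\log n)$. By the Borel--Cantelli lemma it is almost surely $O(\log n)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANV} R. Aimino, M. Nicol, S. Vaienti, {\em Annealed and quenched limit theorems for random expanding dynamical systems}, Probab. Theory Relat. Fields, {\bf 162}, 233--274, (2015)

\bibitem{BM} P.G. Barrientos, D. Malicet, {\em Limit theorems for random matrix products with a simple top Lyapunov exponent}, arXiv:2610.12678

\bibitem{Bar} P. B\'artfai, {\em Die Bestimmung der zu einem wiederkehrenden Prozess geh\"orenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation}, Studia Sci. Math. Hungar., {\bf 1}, 161--168, (1966)

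\bibitem{BS} E. Bashtova, A. Shashkin, {\em Strong Gaussian approximation for cumulative processes}, arXiv:2006.09583

\bibitem{BLW} I. Berkes, W. Liu, W.B. Wu, {\em Koml\'os--Major--Tusn\'ady approximation under dependence}, Ann. Probab., {\bf 42}, 794--817, (2014)

\bibitem{BP} I. Berkes, W. Philipp, {\em Approximation theorems for independent and weakly dependent random vectors}, Ann. Probab., {\bf 7}, 29--54, (1979)

\bibitem{Bor} C. Borell, {\em The Brunn--Minkowski inequality in Gauss space}, Invent. Math., {\bf 30}, 207--216, (1975)

\bibitem{Cha} S. Chatterjee, {\em A new approach to strong embeddings}, Probab. Theory Relat. Fields, {\bf 152}, 231--264, (2012)

\bibitem{CDKM} C. Cuny, J. Dedecker, A. Korepanov, F. Merlev\`ede, {\em Rates in almost sure invariance principle for quickly mixing dynamical systems}, Stoch. Dyn., {\bf 20}, (2020), arXiv:1811.09094

\bibitem{DoH} D. Dolgopyat, Y. Hafouta, {\em Rates of convergence in CLT and ASIP for sequences of expanding maps}, arXiv:2401.08802

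\bibitem{DFGV1} D. Dragi\v{c}evi\'c, G. Froyland, C. Gonz\'alez-Tokman, S. Vaienti, {\em Almost sure invariance principle for random piecewise expanding maps}, Nonlinearity, {\bf 31}, (2018), arXiv:1611.04003

\bibitem{DFGV2} D. Dragi\v{c}evi\'c, G. Froyland, C. Gonz\'alez-Tokman, S. Vaienti, {\em A spectral approach for quenched limit theorems for random expanding dynamical systems}, Commun. Math. Phys., {\bf 360}, (2018), arXiv:1705.02130

\bibitem{DH} D. Dragi\v{c}evi\'c, Y. Hafouta, {\em Almost sure invariance principle for random dynamical systems via Gou\"ezel's approach}, Nonlinearity, {\bf 34}, (2021), arXiv:1912.12332

\bibitem{DHS} D. Dragi\v{c}evi\'c, Y. Hafouta, J. Sedro, {\em A vector-valued almost sure invariance principle for random expanding on average cocycles}, arXiv:2108.08714

\bibitem{Ein} U. Einmahl, {\em Extensions of results of Koml\'os, Major, and Tusn\'ady to the multivariate case}, J. Multivariate Anal., {\bf 28}, 20--68, (1989)

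\bibitem{GZ} F. G\"otze, A.Yu. Zaitsev, {\em Multidimensional Hungarian construction for vectors with almost Gaussian smooth distributions}, arXiv:1402.1420

\bibitem{G10} S. Gou\"ezel, {\em Almost sure invariance principle for dynamical systems by spectral methods}, Ann. Probab., {\bf 38}, 1639--1671, (2010)

\bibitem{HK} Y. Hafouta, Y. Kifer, {\em Nonconventional limit theorems and random dynamics}, World Scientific, (2018)

\bibitem{HH} H. Hennion, L. Herv\'e, {\em Limit theorems for Markov chains and stochastic properties of dynamical systems by quasi-compactness}, Lect. Notes in Math., {\bf 1766}, Springer, (2001)

\bibitem{Kal} O. Kallenberg, {\em Foundations of modern probability}, 2nd edition, Springer, (2002)

\bibitem{KW} S. Karmakar, W.B. Wu, {\em Optimal Gaussian approximation for multiple time series}, Statist. Sinica, {\bf 30}, 1399--1417, (2020)

\bibitem{KMT} J. Koml\'os, P. Major, G. Tusn\'ady, {\em An approximation of partial sums of independent RV's, and the sample DF, I and II}, Z. Wahrsch. verw. Gebiete, {\bf 32}, 111--131, (1975) and {\bf 34}, 33--58, (1976)

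\bibitem{Kor} A. Korepanov, {\em Rates in almost sure invariance principle for dynamical systems with some hyperbolicity}, Commun. Math. Phys., {\bf 363}, 173--190, (2018)

\bibitem{LN} R. Lyons, F. Nazarov, {\em Perfect matchings as IID factors on non-amenable groups}, European J. Combin., {\bf 32}, 1115--1125, (2011)

\bibitem{McD} C. McDiarmid, {\em On the method of bounded differences}, in Surveys in Combinatorics, London Math. Soc. Lecture Note Ser., {\bf 141}, 148--188, (1989)

\bibitem{MN09} I. Melbourne, M. Nicol, {\em A vector-valued almost sure invariance principle for hyperbolic dynamical systems}, Ann. Probab., {\bf 37}, 478--505, (2009)

\bibitem{MR} F. Merlev\`ede, E. Rio, {\em Strong approximation for additive functionals of geometrically ergodic Markov chains}, Electron. J. Probab., {\bf 20}, (2015)

\bibitem{Vil} C. Villani, {\em Optimal transport: old and new}, Springer, (2009)

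\bibitem{You} L.-S. Young, {\em Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math., {\bf 147}, 585--650, (1998)

\bibitem{Zai} A.Yu. Zaitsev, {\em Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments}, ESAIM Probab. Statist., {\bf 2}, 41--108, (1998)

\end{thebibliography}
\end{document}
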